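\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\Cov}{\operatorname{Cov}}

\begin{document}

\title{Capillary condensation and the Kelvin equation for Ising films at all subcritical temperatures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\paragraph{Abstract:}
{\it We study the nearest-neighbour Ising model in dimension $d\geq 3$ between two parallel walls which carry arbitrary summable fields. At every temperature below the critical one we prove that each sufficiently thick film has a first-order phase transition, at a bulk field given asymptotically by the Kelvin equation. The only case left out is that of two walls completely wet by opposite phases, where we show that the conclusion can fail. For opposite walls we also prove that interface localisation in thick films ends at the wetting point, as predicted by Parry and Evans. The proof combines Lebowitz's inequality with chessboard estimates for columns spanning the film.}

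\section{Introduction and main results}

A vapour confined between two walls at distance $D$ condenses at a chemical potential which differs from the bulk value by a term of order $1/D$. The formula for this shift goes back to Kelvin \cite{T}. For the Ising lattice gas, in magnetic language, it predicts a first-order transition at the bulk field
\begin{equation}\label{KELVIN}
 h_D=-\frac{\tau(\cos\theta_1+\cos\theta_2)}{2m^*D}+o(1/D),
\end{equation}
where $m^*$ is the spontaneous magnetisation, $\tau$ is the surface tension and $\theta_1,\theta_2$ are the contact angles of the walls. The scaling and mean-field theories of this {\it capillary condensation} were developed by Fisher \& Nakanishi \cite{FN} and by Evans, Marini Bettolo Marconi \& Tarazona \cite{EMT}. Parry \& Evans \cite{PE} argued that walls favouring opposite phases behave differently: coexistence in a thick film should then end at the wetting point rather than at the bulk critical point. Both predictions are well supported by simulations, see Binder, Landau \& M\"uller \cite{BLM}.

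On the rigorous side, Fr\"ohlich \& Pfister \cite{FP} constructed the wall free energies which define the contact angles. Competition between a wall and a small bulk field was analysed by Borgs \& Koteck\'y \cite{BoK} in cubes at low temperature and by Schonmann \& Shlosman \cite{SS} in planar squares. Bodineau, Ioffe \& Velenik \cite{BIV} derived the macroscopic variational problem for a droplet on a wall. These results concern a single wall, a finite container or a macroscopic limit, and they do not produce a singularity in a film of fixed width. When all fields vanish, coexistence in thick films below the critical temperature follows from Bodineau's slab theorem \cite{B1}. In general, however, the transition takes place in fields of both signs and is not associated with any symmetry. To our knowledge neither its existence nor the formula (\ref{KELVIN}) has been proved outside the reach of low-temperature expansions.

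Here we prove both, in the whole coexistence region. The walls may differ from each other, may be partially or completely wet, and may have long-range tails. There are two main ingredients:
\begin{itemize}
 \item a sharp bound on the cost of prescribing the phase at two heights of the film, given in Section \ref{BANDS}. It rests on the fact that a weak field spread over many layers selects a phase as effectively as a frozen layer. The concavity behind this was used by Fr\"ohlich \& Pfister \cite{FP} for wall free energies, and the replacement of a boundary condition by a weak field appears in \cite{B1};
 \item chessboard estimates in the manner of Koteck\'y \& Shlosman \cite{KS} and Biskup \& Koteck\'y \cite{BK}, applied in Section \ref{COARSE} to columns of fixed width and height $D$. We average over the heights at which the phases are observed, instead of summing over them, and this makes the Peierls bound uniform in $D$.
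\end{itemize}

Subsection \ref{MODEL} introduces the model, Subsection \ref{TENSION} defines the quantities in (\ref{KELVIN}), and Subsection \ref{RESULTS} contains the theorems. We always take $d\geq3$ and write $\nu=d-1$. Signs $s=\pm$ are identified with $\pm1$. The inverse temperature is absorbed into all fields and free energies.

\subsection{Ising films}\label{MODEL}

Let $\mu^\pm$ be the plus and minus states of the zero-field Ising model on $\Z^d$ at inverse temperature $\beta$, and let $m^*=\mu^+(\sigma_0)$. Unless stated otherwise $\beta>\beta_c$, so that $m^*>0$.

A film with $n$ layers in the field $\varphi\in\R^n$ is the Ising model on $(\Z/L\Z)^\nu\times\{1,\dots,n\}$ with weights
$$ \exp\Big(\beta\sum_{x\sim x'}\sigma_x\sigma_{x'}+\sum_{z=1}^n\varphi_zS_z\Big), $$
where the first sum runs over nearest-neighbour bonds and $S_z$ is the sum of the spins in layer $z$. If $Z_{L,n}(\varphi;A)$ is the total weight of an event $A=A_L$, we put
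$$ p_n(\varphi;A):=\limsup_{L\to\infty}L^{-\nu}\log Z_{L,n}(\varphi;A). $$
When there is no constraint we write $p_n(\varphi)$. This is a limit, it does not depend on the lateral boundary conditions, and it is even and convex in $\varphi$. We denote by $e_z$ the unit field on layer $z$ and by $\one_B$ the unit field on a set $B$ of layers. An adjacent layer of spins $s$ acts on layer $z$ as the field $s\beta e_z$.

A {\it wall} is a real sequence $a=(a_z)_{z\geq1}$ with $\|a\|_1=\sum_z|a_z|<\infty$. For walls $a,b$ and a bulk field $h$ we set
$$ \varphi^h_z:=h+a_z+b_{D+1-z}\quad(1\leq z\leq D),\qquad P_D(h):=p_D(\varphi^h). $$
Let $\mu^+_{D,h}$ and $\mu^-_{D,h}$ be the maximal and minimal Gibbs states on $\Z^\nu\times\{1,\dots,D\}$ in this field. Their magnetisations
$$ M^\pm_D(h):=\frac1D\sum_{z=1}^D\mu^\pm_{D,h}(\sigma_{(0,z)}) $$
are the right and left derivatives of $P_D/D$, see the Appendix. They are non-decreasing in $h$, and they change sign at
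\begin{equation}\label{HD}
 h_D:=\inf\{h:\ M_D^+(h)>0\}.
\end{equation}

\subsection{Surface tension and contact angles}\label{TENSION}

Our reference is the film between two layers of plus spins, with pressure $\pi_n:=p_n(\beta e_1+\beta e_n)$. The surface tension is
$$ \tau:=\lim_{n\to\infty}\tau_n,\qquad \tau_n:=\pi_n-p_n(\beta e_1-\beta e_n). $$
This is the usual surface tension in a coordinate direction, because the horizontal and vertical limits in its definition may be taken in either order \cite{MMR}. By Lebowitz \& Pfister \cite{LP}, $\tau>0$ for all $\beta>\beta_c$. For a wall $a$, truncated to its first $n$ entries, put
$$ w_n(a):=p_n(a+\beta e_n)-\pi_n,\qquad w(a):=\lim_{n\to\infty}w_n(a),\qquad \Delta(a):=w(a)-w(-a). $$
By spin flip, $w(sa)$ is the excess pressure of the wall $a$ in contact with the phase $s$. In Section \ref{WALLS} we check that the limit exists and that $|\Delta(a)|\leq\tau$. The contact angle is defined by Young's relation $\tau\cos\theta=\Delta(a)$. The wall is {\it completely wet} by the phase $s$ if $\Delta(a)=s\tau$. For {\it contact walls} $a=\alpha e_1$ the wetting point of \cite{FP} is
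$$ \alpha_w:=\min\{\alpha\geq0:\ \Delta(\alpha e_1)=\tau\}\in(0,\beta]. $$

\subsection{Main results}\label{RESULTS}

If the film is filled with the phase $s$ and the bulk field is $\kappa/D$, then its pressure should exceed $\pi_D$ by approximately
$$ \Psi_s(\kappa):=w(sa)+w(sb)+sm^*\kappa. $$
These two lines cross at
$$ \kappa_*:=-\frac{\Delta(a)+\Delta(b)}{2m^*}. $$
We write $\Psi:=\max(\Psi_+,\Psi_-)$ and $F_D(\kappa):=P_D(\kappa/D)-\pi_D$.

\begin{theorem}\label{MAIN}
 Let $d\geq3$, $\beta>\beta_c$, and let $a,b$ be walls. Then
 \begin{equation}\label{PRESSURE}
  \lim_{D\to\infty}F_D(\kappa)=\Psi(\kappa)\qquad\mbox{for all }\kappa\in\R.
 \end{equation}
 Assume in addition that $\{\Delta(a),\Delta(b)\}\neq\{\tau,-\tau\}$. Then
 \begin{itemize}
  \item for all sufficiently large $D$ the pressure $P_D$ is not differentiable at $h_D$, and
  \begin{equation}\label{JUMP}
   \lim_{D\to\infty}Dh_D=\kappa_*,\qquad \lim_{D\to\infty}M_D^\pm(h_D)=\pm m^*;
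  \end{equation}
  \item for $s=\pm$ and fixed $z$, every limit point of $\mu^s_{D,h_D}(\sigma_{(0,z)})$ as $D\to\infty$ lies between the left and right derivatives of $t\mapsto w(s(a+te_z))$ at $t=0$.
 \end{itemize}
\end{theorem}

The first limit in (\ref{JUMP}) is the Kelvin equation (\ref{KELVIN}). The additional assumption always holds for identical walls.

The temperature range cannot be enlarged. Ding, Song \& Sun \cite{DSS} showed that the difference between the expectations of a spin under plus and minus boundary conditions is largest when all fields vanish. With Griffiths' inequality this gives $M_D^+-M_D^-\leq2m^*$, and $m^*=0$ for $\beta\leq\beta_c$ by \cite{ADS}. For identical walls, therefore, the infimum of those $\beta$ at which the film has a first-order transition tends to $\beta_c$ as $D\to\infty$.

The second theorem concerns the geometry of Parry \& Evans. Here the plus state at $h=0$ may have its interface bound to the upper wall, and the minus state to the lower wall. This is detected by the difference between the two states on the first layer,
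$$ J_D:=\mu^+_{D,0}(\sigma_{(0,1)})-\mu^-_{D,0}(\sigma_{(0,1)}). $$

\begin{theorem}\label{OPPOSITE}
 Let $d\geq3$, $\beta>\beta_c$, $a=\alpha e_1$ and $b=-\alpha e_1$.
 \begin{itemize}
  \item If $0<\alpha<\alpha_w$, then $h_D=0$ for large $D$, $M_D^\pm(0)\to\pm m^*$ and $\liminf_{D\to\infty}J_D>0$.
  \item If $\alpha>\alpha_w$, then $J_D\to0$.
  \item If $\alpha\geq\beta$, then $M_D^+(h)-M_D^-(h)\leq2/D$ for all $D$ and $h$.
 \end{itemize}
\end{theorem}

The last statement shows that the additional assumption of Theorem \ref{MAIN} cannot be dropped. We do not determine the size of the bulk jump for opposite walls with $\alpha_w\leq\alpha<\beta$, and our method gives no rate of convergence in (\ref{JUMP}).

The proofs are arranged as follows. Section \ref{FREEZE} estimates the cost of freezing a layer, and Section \ref{WALLS} collects the properties of $w$. The two ingredients described above occupy Sections \ref{BANDS} and \ref{COARSE}. Section \ref{LOWER} gives the matching lower bound on the pressure, and Section \ref{PROOFS} deduces the theorems. The classical facts that we use are stated in the Appendix.

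\section{Freezing lemma}\label{FREEZE}

In this section we show that a layer inside a band of weak positive field can be frozen at almost the same cost as a layer of the bulk plus phase.

We begin with three elementary tools. First,
\begin{equation}\label{LIP}
 |p_n(\varphi;A)-p_n(\varphi';A)|\leq\|\varphi-\varphi'\|_1 .
\end{equation}
Second, expectations of increasing functions increase with the fields, by the FKG inequality. Given the spins outside a set, each bond leaving the set acts as a field in $[-\beta,\beta]$. We refer to the combination of these two facts as {\it comparison}. Since $m^*$ is the limit of the central magnetisation in cubes with plus boundary conditions, comparison shows that for each $\delta>0$ there are $r(\delta)$ and $h(\delta)>0$ such that
\begin{equation}\label{MAG}
 \langle\sigma_x\rangle\leq m^*+\delta
\end{equation}
whenever the cube of radius $r(\delta)$ around $x$ lies in the system, contains no frozen spin and carries fields at most $h(\delta)$.

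Third, let $\Pi_z^s$ be the event that all spins of layer $z$ equal $s$. Freezing a layer $1<z<n$ splits the film into two independent films:
\begin{equation}\label{SPLIT}
 p_n(\varphi;\Pi_z^s)=\nu\beta+s\varphi_z+p_{z-1}(\varphi_{<z}+s\beta e_{z-1})+p_{n-z}(\varphi_{>z}+s\beta e_1),
\end{equation}
where $\varphi_{<z}$ and $\varphi_{>z}$ are the parts of $\varphi$ below and above $z$. The {\it cost} of freezing layer $z$ to plus is
$$ C_z(\varphi):=p_n(\varphi)-p_n(\varphi;\Pi_z^+)=-\lim_{L\to\infty}L^{-\nu}\log\langle\one_{\Pi^+_z}\rangle_\varphi . $$
Let $c_r$ be the cost of the middle layer in a film of $2r+1$ layers with field $\beta e_1+\beta e_{2r+1}$. The event $\Pi_z^+$ is increasing, so comparison shows that $c_r$ is non-decreasing and at most $\log(1+e^{4d\beta})$. Put $c:=\lim_rc_r$. Again by comparison,
\begin{equation}\label{CLOW}
 C_z(\varphi)\geq c_r\quad\mbox{if $\varphi$ vanishes on }\{z-r,\dots,z+r\}\subseteq\{1,\dots,n\},
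\end{equation}
\begin{equation}\label{CUP}
 C_z(\beta e_1+\beta e_n)\leq c\quad\mbox{for all }1\leq z\leq n.
\end{equation}

From now on $K$ is a positive multiple of $4$. A {\it band} is a set $B=\{k+1,\dots,k+K\}$ of layers, and its {\it middle half} is $\{k+K/4+1,\dots,k+3K/4\}$.

\begin{lemma}\label{WEAK}
 There is a function $\omega$, depending only on $d$ and $\beta$, with $\omega(T)\to0$ as $T\to\infty$ and with the following property. If $T>0$ and $\varphi$ equals $T/K$ on a band $B\subseteq\{1,\dots,n\}$, then some layer $z$ in the middle half of $B$ satisfies
 $$ C_z(\varphi)\leq c+\omega(T). $$
\end{lemma}

Nothing is assumed about $\varphi$ outside $B$, and the bound is uniform in $K$.

\paragraph{Proof}
By comparison, the cost is largest when both layers adjacent to $B$ consist of minus spins. We may thus take $n=K$ and $\varphi=f-g$, where $f=(T/K)\one_B$ and $g=\beta e_1+\beta e_K$.

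Fix $L$ and write $m_z(\psi)=L^{-\nu}\langle S_z\rangle_\psi$. For $u\in[0,\infty)^K$ consider
$$ I(u):=L^{-\nu}\log\frac{Z_{L,K}(u+g)}{Z_{L,K}(u-g)},\qquad \partial_zI(u)=m_z(u+g)-m_z(u-g)\geq0. $$
We have $I(0)=0$ and $I\leq2\|g\|_1=4\beta$. By Lebowitz's inequality (\ref{LEB}), all second derivatives $\partial_z\partial_{z'}I$ are non-positive. Hence $t\mapsto I((t/K)\one_B)$ is concave, and its derivative at $T$ satisfies
$$ \frac1K\sum_{z=1}^K\partial_zI(f)\leq\frac{4\beta}T. $$
Some $z$ in the middle half therefore has $\partial_zI(f)\leq8\beta/T$. Using the sign of the second derivatives once more, we get $\partial_zI(f+te_z)\leq8\beta/T$ for all $t\geq0$. We also have
$$ \partial_zI(f+te_z)\leq1-\tanh(t-2d\beta)\leq2e^{4d\beta-2t}. $$
For every field $\psi$, letting the field on layer $z$ grow to infinity gives
$$ -L^{-\nu}\log\langle\one_{\Pi_z^+}\rangle_\psi=\int_0^\infty\big(1-m_z(\psi+te_z)\big)\,dt. $$
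Subtract this identity for $\psi=f+g$ from the one for $\psi=f-g$, and let $L\to\infty$ along a sequence on which $z$ is constant. We obtain
$$ C_z(f-g)-C_z(f+g)\leq\omega(T):=\int_0^\infty\min\big(8\beta/T,\,2e^{4d\beta-2t}\big)\,dt. $$
Finally, $C_z(f+g)\leq C_z(g)\leq c$ by comparison and (\ref{CUP}), while $\omega(T)\to0$ by dominated convergence. $\Box$

\section{Existence and properties of wall free energies}\label{WALLS}

For contact walls the results of this section go back to Fr\"ohlich \& Pfister \cite{FP}. We include the short proofs because we need them in the film geometry and for general walls.

\begin{lemma}\label{WEXISTS}
 The limit $w(a)$ exists for every wall. The function $w$ is convex and $1$-Lipschitz for $\|\cdot\|_1$, and $|\Delta(a)|\leq\tau=\Delta(\beta e_1)$.
\end{lemma}

\paragraph{Proof}
Each $w_n$ is convex and $1$-Lipschitz, so it suffices to treat finitely supported walls. Let $a\leq a'$ be supported in $\{1,\dots,r\}$ and let $n>r$. The difference $w_n(a')-w_n(a)$ is the limit in $L$ of an integral of expectations of the increasing function $L^{-\nu}\sum_z(a'_z-a_z)S_z$. By comparison it is non-increasing in $n$. It is also bounded, so it converges. Apply this to the pairs $a\leq\max(a,\beta e_1)$ and $\beta e_1\leq\max(a,\beta e_1)$. Since $w_n(\beta e_1)=0$, the sequence $w_n(a)$ converges.

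Next, $w_n(-\beta e_1)=-\tau_n$, which gives $\Delta(\beta e_1)=\tau$. By spin flip,
$$ w_n(a)-w_n(-a)=\lim_{L\to\infty}\int_{-\beta}^\beta m_n(a+te_n)\,dt. $$
Freezing layer $r$ to plus increases the integrand and turns the right-hand side into $\tau_{n-r}$. Thus $\Delta(a)\leq\tau$, and $\Delta$ is odd. $\Box$

\begin{lemma}\label{CONTACT}
 The function $\alpha\mapsto\Delta(\alpha e_1)$ is concave and non-decreasing on $[0,\infty)$, and $\tau/2\leq\alpha_w\leq\beta$. The function $\alpha\mapsto w(\alpha e_1)$ is differentiable on $(0,\infty)$.
\end{lemma}

\paragraph{Proof}
At finite $L$ and $n$, the derivative of the first function is $m_1(\alpha e_1+\beta e_n)-m_1(\alpha e_1-\beta e_n)$. It is non-negative by comparison and non-increasing by (\ref{LEB}). The bounds on $\alpha_w$ follow from $\Delta(\alpha e_1)\leq2\alpha$ and $\Delta(\beta e_1)=\tau$.

The corresponding derivative of the second function is $m_1(\alpha e_1+\beta e_n)\in[0,1]$. It is non-decreasing, and it is concave in $\alpha\geq0$ by the GHS inequality. Hence it is $(1/\alpha_0)$-Lipschitz on $[\alpha_0,\infty)$, uniformly in $L$ and $n$. The limiting function is therefore continuously differentiable on $(0,\infty)$. $\Box$

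\section{Two-band estimate}\label{BANDS}

We now bound the weight of configurations in which two bands have magnetisation close to $\pm m^*$. The bound does not depend on the width of the film or on the positions of the bands.

\begin{lemma}\label{TWO}
 Let $a,b$ be walls and let $\epsilon>0$. There are $\delta>0$ and $K_0$ such that the following holds for all $K\geq K_0$, all $D$ and all signs $s_1,s_2$. If $B_1,B_2\subseteq\{K+1,\dots,D-K\}$ are disjoint bands with $B_1$ below $B_2$, and
 $$ A:=\Big\{s_i\sum_{z\in B_i}S_z\geq(m^*-\delta)KL^\nu\ \mbox{ for }i=1,2\Big\}, $$
 then
 $$ p_D(\varphi^0;A)\leq\pi_D+w(s_1a)+w(s_2b)-\tau\one_{\{s_1\neq s_2\}}+\epsilon. $$
\end{lemma}

\paragraph{Proof}
By (\ref{LIP}) and Lemma \ref{WEXISTS} we may assume that $a$ and $b$ are finitely supported. For large $K$ the field $\varphi^0$ then vanishes on $\{K+1,\dots,D-K\}$. It suffices to prove the bound with $7\epsilon$ in place of $\epsilon$. Choose $T$ with $\omega(T)\leq\epsilon$ and put $\delta:=\epsilon/T$. In this proof $o(1)$ refers to $K\to\infty$ and is uniform in $D$, $B_1$ and $B_2$.

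Let $\varphi':=\varphi^0+(T/K)(s_1\one_{B_1}+s_2\one_{B_2})$. The exponential Chebyshev inequality gives
\begin{equation}\label{STEP1}
 p_D(\varphi^0;A)\leq p_D(\varphi')-2T(m^*-\delta).
\end{equation}
Apply Lemma \ref{WEAK}, or its spin-flipped version, to $B_1$. Split the film by (\ref{SPLIT}), and apply the lemma to $B_2$ in the upper piece. This yields layers $z_i$ in the middle halves of $B_i$ such that, with $\Pi:=\Pi_{z_1}^{s_1}\cap\Pi_{z_2}^{s_2}$,
\begin{equation}\label{STEP2}
 p_D(\varphi')\leq p_D(\varphi';\Pi)+2c+2\epsilon.
\end{equation}

Keeping the two layers frozen, we remove the band fields by linear interpolation. Take $K$ so large that $T/K\leq h(\delta)$. Along the interpolation, (\ref{MAG}) and its flipped version give $s_im_z\leq m^*+\delta$ for all $z\in B_i$ apart from those within distance $r(\delta)$ of $z_i$ or of the complement of $B_i$. There are at most $4r(\delta)+1$ such layers in each band. Consequently
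\begin{equation}\label{STEP3}
 p_D(\varphi';\Pi)\leq p_D(\varphi^0;\Pi)+2T(m^*+\delta)+o(1).
\end{equation}

The frozen layers cut the film into pieces with $n_1=z_1-1$, $n_2=z_2-z_1-1$ and $n_3=D-z_2$ layers. Each $n_i$ is at least $K/2$. By (\ref{SPLIT}),
$$ p_D(\varphi^0;\Pi)=2\nu\beta+\sum_{i=1}^3\pi_{n_i}+w_{n_1}(s_1a)+w_{n_3}(s_2b)-\tau_{n_2}\one_{\{s_1\neq s_2\}}. $$
If we freeze the same two layers to plus in the reference film, (\ref{CLOW}) gives
$$ \pi_D\geq2c_{K/4}+2\nu\beta+\sum_{i=1}^3\pi_{n_i}. $$
Hence
\begin{equation}\label{STEP4}
 p_D(\varphi^0;\Pi)\leq\pi_D-2c+w(s_1a)+w(s_2b)-\tau\one_{\{s_1\neq s_2\}}+o(1).
\end{equation}
When (\ref{STEP1})--(\ref{STEP4}) are added, the terms $2c$ and $2Tm^*$ cancel. The remaining error is $2\epsilon+4T\delta+o(1)=6\epsilon+o(1)$. $\Box$

\section{Coarse-graining estimates}\label{COARSE}

This section converts Lemma \ref{TWO} into bounds for events in a single column. The film has width $D$ and field $\varphi^{\kappa/D}$, where $|\kappa|\leq R$ for a fixed $R$. We use parameters $\gamma,\delta\in(0,1/4)$ and $K$. They will be chosen in this order, and always before $D$.

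\subsection{Cubes and columns}

Let $Q:=\{0,\dots,K\}^\nu\times\{1,\dots,K\}$. Give a site the weight $2^{-k}$ if exactly $k$ of its horizontal coordinates belong to $\{0,K\}$. Averages of spins over cubes, columns and their layers are taken with these weights. We say that $Q$ has {\it type} $s=\pm$ if
\begin{description}
 \item[(T1)] the average spin in $Q$ is within $\delta$ of $sm^*$,
 \item[(T2)] the sum of the spins on each of the $2\nu$ vertical faces of $Q$ is non-zero and has sign $s$.
\end{description}
Otherwise $Q$ has type $0$. The same definition applies to translates of $Q$. Since $\mu^+(\sigma_x\sigma_{x'})\to(m^*)^2$ as $|x-x'|\to\infty$, Chebyshev's inequality gives
\begin{equation}\label{PURE}
 \mu^+(Q\mbox{ has type }0)=\mu^-(Q\mbox{ has type }0)\longrightarrow0\qquad(K\to\infty).
\end{equation}

The {\it column} $\{0,\dots,K\}^\nu\times\{1,\dots,D\}$ contains the cubes $Q_j:=Q+(0,jK)$ for $1\leq j\leq n$, where now $n:=\lfloor D/K\rfloor-2$. Their layers form disjoint bands in $\{K+1,\dots,D-K\}$. Let $\xi_+,\xi_-,\xi_0$ be the fractions of these cubes having the three types. The events
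$$ E_0:=\{\xi_0>\delta\},\qquad E_1:=\{\xi_0\leq\delta,\ \xi_+\geq\gamma,\ \xi_-\geq\gamma\},\qquad G_\pm:=\{\xi_0\leq\delta,\ \xi_\mp<\gamma\} $$
partition the configuration space. A column is {\it good of sign $s$} on $G_s$, and {\it bad} on $E_0\cup E_1$.

We translate the column by the vectors of $K\Z^\nu$. Neighbouring columns share a vertical face, and $\xi_s>1/2$ on $G_s$. By {\bf (T2)}, neighbouring good columns therefore have the same sign.

Let $\bar\sigma$ be the average spin in the column and $Y_z$ the average spin in its layer $z$. The cubes miss at most $3K$ layers, so
$|\bar\sigma-m^*(\xi_+-\xi_-)|\leq\delta+\xi_0+6K/D$. For $D\geq6K/\delta$ this implies
\begin{equation}\label{COLMAG}
 |\bar\sigma|\leq(1-2\gamma)m^*+3\delta\ \mbox{ on }E_1,\qquad |\bar\sigma-sm^*|\leq2\gamma+4\delta\ \mbox{ on }G_s.
\end{equation}

\subsection{Chessboard bounds}

Take $L=NK$ with $N$ a power of $2$. If each vertical line of $D$ spins is regarded as one spin, the film is a nearest-neighbour system on the torus $(\Z/L\Z)^\nu$. It is thus reflection positive for reflections through sites. All column events that we use are invariant under the horizontal reflections of the column. For such an event $A$, let $A^y$ be its translate by $Ky$, and put
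$$ \zeta_N(A):={\mathbb P}\Big(\bigcap_{y\in(\Z/N\Z)^\nu}A^y\Big)^{1/N^\nu},\qquad \zeta(A):=\limsup_{N\to\infty}\zeta_N(A), $$
where $\mathbb P$ is the Gibbs measure of the film. The chessboard estimate \cite{FL}, see also Section 2.2 of \cite{BK}, states that for distinct $y_1,\dots,y_k$
\begin{equation}\label{CHESS}
 {\mathbb P}\Big(\bigcap_{i=1}^kA_i^{y_i}\Big)\leq\prod_{i=1}^k\zeta_N(A_i).
\end{equation}
It implies a weighted form of the usual subadditivity of $\zeta$: for finitely many $\lambda_i\geq0$,
\begin{equation}\label{SUBADD}
 \one_A\leq\sum_i\lambda_i\one_{A_i}\quad\Longrightarrow\quad\zeta(A)\leq\sum_i\lambda_i\zeta(A_i).
\end{equation}
To see this, insert the bound on $\one_A$ in every column, expand the product and apply (\ref{CHESS}) to each term.

\begin{lemma}\label{IMPURE}
 Given $\delta$, for every sufficiently large $K$ we have $\zeta(E_0)\to0$ as $D\to\infty$, uniformly in $|\kappa|\leq R$.
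\end{lemma}

\paragraph{Proof}
By Bodineau \cite{B2}, see also Raoufi \cite{R}, every translation-invariant Gibbs state of the zero-field model on $\Z^d$ is a mixture of $\mu^+$ and $\mu^-$. The same is true of a $K\Z^d$-invariant Gibbs state. Indeed, the average of its translates is such a mixture, and the decomposition into extremal states is unique.

Choose $K$ so large that the probability in (\ref{PURE}) is at most $\delta/4$. Consider the model on $\Z^d$ with an extra weight $e^\lambda$ for each cube $Q+x$, $x\in K\Z^d$, of type $0$. Its interaction is periodic and has finite range. Let $q(\lambda)$ be its pressure per cube and $\mu_\lambda$ one of its $K\Z^d$-invariant Gibbs states. By Jensen's inequality,
$$ q(\lambda)-q(0)\leq\lambda\,\mu_\lambda(Q\mbox{ has type }0). $$
Limit points of $\mu_\lambda$ as $\lambda\downarrow0$ are periodic Ising Gibbs states. So we can fix $\lambda>0$ with $q(\lambda)-q(0)\leq\lambda\delta/2$.

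Let $X$ count the cubes of type $0$ in all columns of the film. The fields change the logarithm of a partition function by at most $(\|a\|_1+\|b\|_1+R)K^\nu N^\nu$. By the existence of the bulk pressure,
$$ \limsup_{N\to\infty}N^{-\nu}\log{\mathbb E}\,e^{\lambda X}=n\big(q(\lambda)-q(0)\big)+o(n)\qquad(D\to\infty), $$
uniformly in $|\kappa|\leq R$. If $E_0$ occurs in every column then $X\geq\delta nN^\nu$. Hence $\log\zeta(E_0)\leq-\lambda\delta n/2+o(n)$. $\Box$\\

To state the bound for $E_1$ we introduce
\begin{equation}\label{GAP}
 \Gamma(\gamma):=\tau-\max(|\Delta(a)|,|\Delta(b)|)+2\gamma m^*|\kappa_*|.
\end{equation}
By Lemma \ref{WEXISTS} we have $\Gamma(\gamma)\geq0$, with equality exactly when $\{\Delta(a),\Delta(b)\}=\{\tau,-\tau\}$.

\begin{lemma}\label{COLUMN}
 Fix $R,\gamma,\epsilon>0$, a layer $z$ and $t,v\in\R$. If $\delta$ is small enough, then $K$ large enough and then $D$ large enough, we have for all $|\kappa|\leq R$ and $s=\pm$
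 \begin{equation}\label{ZE}
  K^{-\nu}\log\zeta(E_1)\leq\Psi(\kappa)-F_D(\kappa)-\Gamma(\gamma)+\epsilon,
 \end{equation}
 \begin{equation}\label{ZG}
  K^{-\nu}\log\zeta(G_s)\leq\Psi_s(\kappa)-F_D(\kappa)+2\gamma R+\epsilon.
 \end{equation}
 Moreover, (\ref{ZG}) remains true if $G_s$ is replaced by $G_s\cap\{tY_z\geq tv\}$ and
 \begin{equation}\label{TILT}
  w(s(a+te_z))-w(sa)-tv
 \end{equation}
 is added to the right-hand side.
\end{lemma}

\paragraph{Proof}
Take $\delta$ so small that $4\delta R\leq\epsilon/3$ and that Lemma \ref{TWO} holds with error $\epsilon/3$ for both pairs of walls $(a,b)$ and $(a+te_z,b)$. Decreasing $\delta$ only shrinks the event in that lemma. Take $K$ large enough for the lemma and so that $K^{-\nu}\log\gamma^{-2}\leq\epsilon/3$.

For $j<j'$ let $A_{jj'}^{s_1,s_2}$ be the event that $Q_j$ has type $s_1$ and $Q_{j'}$ has type $s_2$. There are fewer than $n^2$ events of the form $A_{jj'}^{s,-s}$, and on $E_1$ at least $\gamma^2n^2$ of them occur. Thus
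$$ \one_{E_1}\leq\frac1{\gamma^2n^2}\sum_{s,\,j<j'}\one_{E_1\cap A_{jj'}^{s,-s}}, $$
and (\ref{SUBADD}) gives
\begin{equation}\label{AVERAGE}
 \zeta(E_1)\leq\gamma^{-2}\max_{s,\,j<j'}\zeta\big(E_1\cap A_{jj'}^{s,-s}\big).
\end{equation}
The prefactor does not depend on $D$.

Suppose that $E_1\cap A_{jj'}^{s,-s}$ occurs in every column. The weights of a site in the columns containing it add up to one. By {\bf (T1)}, the event $A$ of Lemma \ref{TWO} therefore occurs for the bands of $Q_j$ and $Q_{j'}$. By (\ref{COLMAG}), the bulk field contributes at most $|\kappa|((1-2\gamma)m^*+3\delta)L^\nu$ to the exponent of the weight. Dividing by the partition function and using (\ref{AVERAGE}), we find
$$ K^{-\nu}\log\zeta(E_1)\leq\max_s\big[w(sa)+w(-sb)\big]-\tau+(1-2\gamma)m^*|\kappa|-F_D(\kappa)+\epsilon. $$
With $W:=\frac12[w(a)+w(-a)+w(b)+w(-b)]$ we have
\begin{equation}\label{LINES}
 \Psi_s(\kappa)=W+sm^*(\kappa-\kappa_*),\qquad \max_s\big[w(sa)+w(-sb)\big]=W+\tfrac12|\Delta(a)-\Delta(b)|.
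\end{equation}
Furthermore, $(1-2\gamma)|\kappa|\leq(1-2\gamma)|\kappa_*|+|\kappa-\kappa_*|$ and
$$ \tfrac12|\Delta(a)-\Delta(b)|+m^*|\kappa_*|=\max(|\Delta(a)|,|\Delta(b)|). $$
Substituting these relations gives (\ref{ZE}).

On $G_s$ more than half of the cubes have type $s$. For $n\geq4$, at least $n^2/16\geq\gamma^2n^2$ of the events $A_{jj'}^{s,s}$ then occur. We repeat the argument with $s_1=s_2=s$. By (\ref{COLMAG}) the bulk field now contributes at most $(sm^*\kappa+(2\gamma+4\delta)R)L^\nu$, and (\ref{ZG}) follows.

If in addition $tY_z\geq tv$ in every column, then $tS_z\geq tvL^\nu$. The weight of a configuration is then at most $e^{-tvL^\nu}$ times its weight for the walls $(a+te_z,b)$. Applying Lemma \ref{TWO} to these walls produces the extra term (\ref{TILT}). $\Box$

\section{Lower bound}\label{LOWER}

The bounds of Lemma \ref{COLUMN} involve the unknown quantity $F_D$. We bound it from below by forcing one phase into the interior of the film.

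\begin{lemma}\label{LOW}
 For all $R,\epsilon>0$ and all sufficiently large $D$ we have $F_D\geq\Psi-\epsilon$ on $[-R,R]$.
\end{lemma}

\paragraph{Proof}
The functions $F_D$ and $\Psi$ are $1$-Lipschitz in each of $\kappa$, $a$ and $b$, and they are unchanged when all three change sign. It is therefore enough to prove $\liminf_DF_D(\kappa)\geq\Psi_+(\kappa)$ for fixed $\kappa$ and finitely supported walls.

Fix $r$, and then $n$ so large that the walls are supported in $\{1,\dots,n-r\}$. Freeze the layers $n+1$ and $D-n$ to plus, leaving $k=D-2n-2$ layers between them. By (\ref{LIP}), the bulk field on any fixed number of layers contributes $o(1)$ as $D\to\infty$. Hence (\ref{SPLIT}) and (\ref{CLOW}) give
$$ P_D(\kappa/D)\geq2c_r+2\nu\beta+2\pi_n+w_n(a)+w_n(b)+p_k\big(\beta e_1+\beta e_k+(\kappa/D)\one\big)-o(1), $$
where $\one$ is the unit field on all $k$ layers. In the reference film, (\ref{SPLIT}) and (\ref{CUP}) give
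$$ \pi_D\leq2c+2\nu\beta+2\pi_n+\pi_k. $$

We compute the pressure of the middle piece with lateral plus boundary conditions. Without the bulk field, every spin then has expectation at least $m^*$. By (\ref{MAG}), spins further than $r(\delta)$ from the boundary have expectation at most $m^*+\delta$. As $\delta$ is arbitrary and $k/D\to1$, Jensen's inequality yields, for either sign of $\kappa$,
$$ p_k\big(\beta e_1+\beta e_k+(\kappa/D)\one\big)\geq\pi_k+m^*\kappa-o(1). $$
Altogether $\liminf_DF_D(\kappa)\geq w_n(a)+w_n(b)+m^*\kappa-2(c-c_r)$. Let $n\to\infty$ and then $r\to\infty$. $\Box$

\section{Proof of the main theorems}\label{PROOFS}

\subsection{Upper bound for (\ref{PRESSURE})}

By (\ref{SUBADD}) we have $1\leq\zeta(E_0)+\zeta(E_1)+\zeta(G_+)+\zeta(G_-)$. Choose the parameters as in Lemmas \ref{IMPURE} and \ref{COLUMN}. For large $D$ one of the last three terms is then at least $1/4$. Since $\Gamma(\gamma)\geq0$, (\ref{ZE}) and (\ref{ZG}) imply
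$$ F_D(\kappa)\leq\Psi(\kappa)+2\gamma R+\epsilon+K^{-\nu}\log4\qquad(|\kappa|\leq R). $$
The error can be made arbitrarily small. Together with Lemma \ref{LOW} this proves (\ref{PRESSURE}) for all pairs of walls.

\subsection{Existence and location of the jump}\label{LOCATION}

Assume from now on that $\{\Delta(a),\Delta(b)\}\neq\{\tau,-\tau\}$. Put $R:=|\kappa_*|+1$ and fix $0<\eta<m^*/8$.

We recall the Peierls argument on $\Z^2$. There is $\rho=\rho(\eta)\in(0,\eta]$ with the following property. If every finite set of $k$ sites is entirely bad with probability at most $\rho^k$, then any two sites are joined by a nearest-neighbour path of good sites with probability at least $1-\eta$. Indeed, for small $\rho$ there is almost surely no infinite $*$-connected bad path. So if the two sites are not joined, one of them is bad or is surrounded by a $*$-connected bad circuit. This has probability at most $2\sum_{k\geq1}k(8\rho)^k$.

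Choose $\gamma\leq\eta$ with $2\gamma R\leq m^*\eta$. Since $\Gamma(\gamma)>0$, we may choose $0<\epsilon\leq\frac14\min(\Gamma(\gamma),m^*\eta)$. Then take $\delta\leq\eta$ small enough for Lemma \ref{COLUMN}. For large $K$ and then large $D$, Lemmas \ref{COLUMN} and \ref{LOW} together with (\ref{LINES}) give, for $|\kappa|\leq R$,
$$ \zeta(E_1)\leq e^{-K^\nu\Gamma(\gamma)/2},\qquad \zeta(G_s)\leq e^{-K^\nu m^*\eta/2}\ \mbox{ if }s(\kappa-\kappa_*)\leq-\eta. $$
Using also Lemma \ref{IMPURE}, we can fix $K$ so that for all large $D$ and all $|\kappa|\leq R$
\begin{equation}\label{SMALL}
 \zeta(E_0\cup E_1)\leq\rho,\qquad \zeta(G_s)\leq\rho\ \mbox{ if }s(\kappa-\kappa_*)\leq-\eta.
\end{equation}

Fix such a $D$. Call $h\in[-R/D,R/D]$ {\it regular} if $P_D$ is differentiable at $h$. By convexity, all but countably many $h$ in this interval are regular. At a regular field the film has a unique Gibbs state $\mu$. It is the limit of the torus measures, and it is invariant and mixing under horizontal translations.

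By (\ref{CHESS}) and (\ref{SMALL}), the Peierls argument applies to the columns indexed by a coordinate plane $\Z^2\subseteq\Z^\nu$. This is where $d\geq3$ is needed. Neighbouring good columns have the same sign, so any two columns in this plane are good and of the same sign with probability at least $1-\eta$. Sending their distance to infinity gives
$$ \mu(G_+)^2+\mu(G_-)^2\geq1-\eta. $$
As $G_+$ and $G_-$ are disjoint, there is a sign $s=s(h)$ with $\mu(G_s)\geq1-\eta$. Now $M_D^\pm(h)=\mu(\bar\sigma)$, and (\ref{COLMAG}) yields
\begin{equation}\label{FORBIDDEN}
 |M^\pm_D(h)-s(h)m^*|\leq2\gamma+4\delta+2\eta\leq8\eta<m^*.
\end{equation}
In particular $s(h)$ is the sign of the magnetisation. By (\ref{HD}), $s(h)=+$ for regular $h>h_D$ and $s(h)=-$ for regular $h<h_D$.

Since $\mu(G_s)\leq\zeta(G_s)$, the second bound in (\ref{SMALL}) forces $s(h)=+$ for $Dh\geq\kappa_*+\eta$ and $s(h)=-$ for $Dh\leq\kappa_*-\eta$. Hence
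$$ |Dh_D-\kappa_*|\leq\eta. $$
Let $h$ tend to $h_D$ from either side through regular fields. The function $M_D^+$ is right-continuous and $M_D^-$ is left-continuous, so (\ref{FORBIDDEN}) gives $|M_D^s(h_D)-sm^*|\leq8\eta$ for $s=\pm$. Thus $M^-_D(h_D)<0<M^+_D(h_D)$, and $P_D$ is not differentiable at $h_D$. As $\eta$ is arbitrary, (\ref{JUMP}) follows.

\subsection{The coexisting states near a wall}

Fix $z$ and $s$. Let $u_-\leq u_+$ be the one-sided derivatives at $0$ of the convex function $u(t):=w(s(a+te_z))$. They lie in $[-1,1]$. Given $\eta$ as above, choose $t_0>0$ so small that (\ref{TILT}) is at most $-t_0\eta/2$ for both pairs
$$ (t,v)=(t_0,\,u_++\eta)\qquad\mbox{and}\qquad(t,v)=(-t_0,\,u_--\eta). $$
Repeat Subsection \ref{LOCATION} with the extra requirement $2\gamma R+2\epsilon\leq t_0\eta/4$. By the last part of Lemma \ref{COLUMN} and by Lemma \ref{LOW}, each of the events
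$$ G_s\cap\{Y_z\geq u_++\eta\},\qquad G_s\cap\{Y_z\leq u_--\eta\} $$
then has $\zeta\leq e^{-K^\nu t_0\eta/4}$. This is at most $\eta$ when $K$ is large.

At a regular field with $s(h)=s$ we have $\mu(G_s)\geq1-\eta$ and $|Y_z|\leq1$. Therefore
$$ u_--5\eta\leq\mu(Y_z)=\mu(\sigma_{(0,z)})\leq u_++5\eta. $$
Letting $h$ tend to $h_D$ from the side $s$ gives the same bounds for $\mu^s_{D,h_D}$. The proof of Theorem \ref{MAIN} is complete. $\Box$

\subsection{Opposite walls}

We turn to Theorem \ref{OPPOSITE}, writing $w(\alpha)$ and $\Delta(\alpha)$ for $w(\alpha e_1)$ and $\Delta(\alpha e_1)$.

Let $0<\alpha<\alpha_w$. Then $0\leq\Delta(\alpha)<\tau$, so all of Theorem \ref{MAIN} applies. Flipping the spins and turning the film upside down shows that $P_D$ is even. For large $D$ its derivative jumps from a negative to a positive value at $h_D$, and hence also at $-h_D$. This forces $h_D=0$, and (\ref{JUMP}) gives $M_D^\pm(0)\to\pm m^*$.

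By Lemma \ref{CONTACT} the derivative $w'(\alpha)$ exists. The right derivative of $t\mapsto w(-\alpha-t)$ at $0$ is $w'(\alpha)-\Delta'(\alpha+)$. The last part of Theorem \ref{MAIN} and the concavity of $\Delta$ now give
$$ \liminf_{D\to\infty}J_D\geq\Delta'(\alpha+)\geq\frac{\tau-\Delta(\alpha)}{\alpha_w-\alpha}>0. $$

Next let $\alpha>\alpha_w$. By (\ref{PRESSURE}), the convex functions $t\mapsto p_D((\alpha+t)e_1-\alpha e_D)-\pi_D$ converge, for $|t|<\alpha-\alpha_w$, to
$$ \max\big(w(\alpha+t)+w(-\alpha),\ w(-\alpha-t)+w(\alpha)\big)=w(\alpha+t)+w(\alpha)-\tau. $$
The limit is differentiable at $0$. Hence both one-sided derivatives at $0$ converge to $w'(\alpha)$. By (\ref{DERIV}) their difference is $J_D$, so $J_D\to0$.

Finally let $\alpha\geq\beta$. The case $D=1$ is trivial, so take $D\geq2$ and any $h$. Write $\mu_t$ for the minimal Gibbs state in the field $\varphi^h+te_1$. We claim that
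\begin{equation}\label{ORDER}
 \mu^+_{D,h}\leq\mu_t\quad\mbox{stochastically, for every }t>0.
\end{equation}
As $t\downarrow0$, the states $\mu_t$ decrease to a Gibbs state $\mu_{0+}\leq\mu^+_{D,h}$ for $\varphi^h$. By (\ref{DERIV}) and convexity, $\mu_t(\sigma_x)\geq\mu^+_{D,h}(\sigma_x)$ for $x$ in the first layer. So in a monotone coupling of $\mu_{0+}$ and $\mu^+_{D,h}$ the two configurations agree almost surely on that layer. If they agree almost surely at a site $x$ of layer $z$, then by the DLR equations the function
$$ \tanh\Big(\beta\sum_{x'\sim x}\sigma_{x'}+\varphi^h_z\Big) $$
has the same expectation in both states. It is strictly increasing in each neighbouring spin, so the configurations also agree at all neighbours of $x$. Thus $\mu_{0+}=\mu^+_{D,h}$, which proves (\ref{ORDER}).

Now compare $\mu_t$, on the layers $2,\dots,D$, with the state $\mu^-_{D,h}$ shifted up by one layer. Both are limits of finite-volume measures with lateral minus boundary conditions. Apart from $h$, the first system puts a field at most $\beta$ on layer $2$, coming from layer $1$, and the field $-\alpha$ on layer $D$. The shifted system puts the field $\alpha\geq\beta$ on layer $2$, and a field at least $-\beta\geq-\alpha$ on layer $D$. By comparison the shifted state is the larger one. With (\ref{ORDER}) this gives
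$$ \mu^+_{D,h}(\sigma_{(0,z)})\leq\mu^-_{D,h}(\sigma_{(0,z-1)}),\qquad z=2,\dots,D. $$
Summing over $z$, we obtain
$$ D\big(M_D^+(h)-M_D^-(h)\big)\leq\mu^+_{D,h}(\sigma_{(0,1)})-\mu^-_{D,h}(\sigma_{(0,D)})\leq2. $$
This completes the proof of Theorem \ref{OPPOSITE}. $\Box$

\section{Appendix}

We record the classical facts used above. General background on the Ising model can be found in Friedli \& Velenik \cite{FV}.

\subsection{Extremal states of a film}

For $\varphi\in\R^n$, lateral plus and minus boundary conditions define Gibbs states $\mu^\pm_\varphi$ on $\Z^\nu\times\{1,\dots,n\}$. They are extremal and invariant under horizontal translations, hence mixing, and every Gibbs state lies stochastically between them. For $u\geq0$, the state $\mu^+_{\varphi+tu}$ is right-continuous in $t$ and $\mu^-_{\varphi+tu}$ is left-continuous. These statements follow from the FKG inequality exactly as on $\Z^d$, see Lebowitz \& Martin-L\"of \cite{LM} and Chapter 3 of \cite{FV}.

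By Jensen's inequality, the expectation of $\sum_zu_z\sigma_{(0,z)}$ in a horizontally invariant Gibbs state is a subgradient of the pressure in the direction $u$. Together with the one-sided continuity this gives
\begin{equation}\label{DERIV}
 \frac{d}{dt}\,p_n(\varphi+tu)\Big|_{t=0\pm}=\sum_{z=1}^nu_z\,\mu^\pm_\varphi(\sigma_{(0,z)}),\qquad u\geq0.
\end{equation}
If the two derivatives agree for $u=\one$, then $\mu^+_\varphi=\mu^-_\varphi$ and the Gibbs state is unique.

\subsection{The GHS and Lebowitz inequalities}

Consider an Ising model with ferromagnetic pair interactions on a finite graph. The GHS inequality \cite{GHS} says that, while all fields are non-negative, each covariance $\Cov(\sigma_x,\sigma_{x'})$ is non-increasing in every field. Lebowitz's inequality \cite{L} says that for site-dependent fields $f,g\geq0$
\begin{equation}\label{LEB}
 \Cov_{f+g}(\sigma_x,\sigma_{x'})\leq\Cov_{f-g}(\sigma_x,\sigma_{x'}).
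\end{equation}
It matters for us that $f-g$ may take both signs, so we recall the proof, following Ellis \& Monroe \cite{EM}.

Let $\sigma$ and $\sigma'$ be independent samples in the fields $f+g$ and $f-g$. Put $t=(\sigma+\sigma')/2$ and $q=(\sigma-\sigma')/2$, and let $(\tilde t,\tilde q)$ be an independent copy of $(t,q)$. In the variables
$$ X^1=t+\tilde t,\qquad X^2=t-\tilde t,\qquad X^3=q+\tilde q,\qquad X^4=\tilde q-q $$
the joint weight is
$$ \exp\Big(\beta\sum_{x\sim x'}\sum_{i=1}^4X^i_xX^i_{x'}+2\sum_x\big(f_xX^1_x+g_xX^3_x\big)\Big). $$
At a single site, the uniform measure is invariant under changing the signs of any two of the $X^i$. A monomial in the $X^i$ therefore has mean zero unless its four exponents have the same parity. In that case it is non-negative, because $X^1X^2X^3X^4=(t^2-\tilde t^{\,2})^2$. Expanding the exponential gives $\langle X^2_xX^4_{x'}\rangle\geq0$. This expectation is half the difference between the right and left sides of (\ref{LEB}).

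\end{document}
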